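\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Aloc}{\mathcal{A}_{\rm loc}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathsf{D}}

\begin{document}

\title{Yang--Baxter maps and return to equilibrium\\ in the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Return to equilibrium is proved for the infinite quantum Heisenberg chain, and for
the XXZ chain with $|\Delta|\le 1$, at every positive temperature and in every
longitudinal field. Apart from a simple eigenvalue at zero, the Liouvillean has purely
absolutely continuous spectrum. The proof uses Yang--Baxter transfer maps which, on the
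invariants of the symmetry group of the chain, connect the identity analytically to the
lattice shift. The method also applies to the $SU(d)$ chains and to the integrable
isotropic chains of higher spin.
\end{abstract}

\section{Introduction}

The question whether an infinite isolated quantum system forgets a local disturbance
was given its present mathematical form by Robinson \cite{Rob}. For the XY chain, which
reduces to free fermions, it was analysed by Araki and Barouch \cite{AB} and by Araki
\cite{ArXY}. Weak local perturbations of the ideal Fermi gas were treated by Botvich and
Malyshev \cite{BM}. A spectral approach was developed by Jak\v{s}i\'c and Pillet
\cite{JP} and by Bach, Fr\"ohlich and Sigal \cite{BFS} for small systems coupled to a
free field. In each of these cases the relaxation is inherited from a free dynamics.

Let $\tau_t$ be the time evolution and $\omega$ a thermal equilibrium state. The system
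\emph{returns to equilibrium} if
\begin{equation}
\lim_{t\to\pm\infty}\varphi\big(\tau_t(B)\big)=\omega(B) \label{eq:RtE}
\end{equation}
for every observable $B$ and every state $\varphi$ given by a density matrix in the GNS
representation of $\omega$. These states include the results of local operations on
$\omega$ and the Gibbs states of locally perturbed Hamiltonians. The companion property
is \emph{mixing},
\begin{equation}
\lim_{t\to\pm\infty}\omega\big(A\,\tau_t(B)\big)=\omega(A)\,\omega(B)\,. \label{eq:mix}
\end{equation}

Much less is known when the interaction extends over the whole lattice. A related
problem, the asymptotic abelianness of the Heisenberg dynamics in several dimensions,
appears in Simon's list \cite{Sim}. The closest general result is due to Ampelogiannis
and Doyon \cite{AD}, who proved a time-averaged form of (\ref{eq:mix}) along space-time
rays of almost every velocity. No theorem of that generality can include the velocity
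zero, as the Ising chain shows. For the Heisenberg chain the decay of correlations is
predicted by hydrodynamics (see the review \cite{GV}), while rigorous estimates such as
Prosen's \cite{Pro} bound transport coefficients from below. To our knowledge, neither
(\ref{eq:RtE}) nor (\ref{eq:mix}) has been established for an XXZ chain with
$\Delta\neq0$ at any positive temperature, including the infinite one.

Our construction has a parallel in discrete integrable systems. Papageorgiou and Tongas
\cite{PT} studied the transformations of two-field chains which exchange neighbouring
parameters \cite{AY} and satisfy a braid relation. Their idea was to take as Yang--Baxter
(YB) variables the invariants of a symmetry group, such as
$(u,v)\mapsto(e^{\varepsilon}u,e^{-\varepsilon}v)$, attached to the edges of the lattice.
The XXZ chain, whose fields are operator-valued, has a symmetry of the same
form, and its exchange transformations are built from one edge invariant. What we gain
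by passing to invariants is that, on them, the associated transfer maps \cite{Ves} join
the identity to the shift. This allows ergodicity in time to be deduced from clustering
in space. Charged observables are then controlled through their two-point invariants.

We also use the boost operator of Tetel'man \cite{Tet} and of Sogo and Wadati \cite{SW}.
That a boost can produce clustering in time is known for Poincar\'e and Galilei invariant
field theories, from the work of Maison \cite{Mai} and of Narnhofer and Thirring
\cite{NT}. The lattice boost does not preserve the Gibbs state, and we estimate the
defect by the argument of Mermin and Wagner \cite{MW}.

Here we prove (\ref{eq:RtE}) and (\ref{eq:mix}) for the XXZ chain with $|\Delta|\le1$,
including the isotropic ferromagnet and antiferromagnet, at all positive temperatures.
Section \ref{sec2} describes the chain and the known results that we need. The transfer
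maps are constructed in section \ref{sec3}, and the commuting flows which they generate
in section \ref{sec4}. Section \ref{sec5} contains the decay estimates. The main result,
theorem \ref{thm:main}, is obtained in section \ref{sec6}, together with a weaker
statement for $|\Delta|>1$. Chains with more components are treated in section
\ref{sec7}, and section \ref{sec8} lists what remains open.

\section{The XXZ chain as a two-field lattice system}
\label{sec2}

Let $\A$ be the $C^*$-algebra generated by the Pauli matrices $\sigma^a_x$, $a=1,2,3$,
$x\in\mathbb{Z}$. We write $\A_\Lambda$ for the observables supported in a finite
interval $\Lambda$ and $\Aloc$ for the union of these algebras. The shift $x\mapsto x+1$
is denoted by $\vartheta$, and the normalized partial trace onto $\A_{[-N,N]}$ by $\Pi_N$.

The two fields $u_x=\frac12(\sigma^1_x+i\sigma^2_x)$ and $v_x=u_x^*$ generate $\A$. The
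symmetry group is
\begin{equation}
G:\ (u_x,v_x)\mapsto(e^{i\varepsilon}u_x\,,\,e^{-i\varepsilon}v_x)\,,\qquad
\varepsilon\in\mathbb{R}\,. \nonumber
\end{equation}
An observable has \emph{charge} $m$ if $G$ multiplies it by $e^{im\varepsilon}$, and it
is an \emph{invariant} if $m=0$. Every local observable is a finite sum of local
observables of definite charge. To the edge $(x,x+1)$ we attach the invariant
\begin{equation}
y_x=u_x\,v_{x+1}+v_x\,u_{x+1}\,. \nonumber
\end{equation}
Its eigenvalues are $0,\pm1$, and $y_x^2=\frac12(1-\sigma^3_x\sigma^3_{x+1})$. The
energy density of the XXZ chain with anisotropy $\Delta\in\mathbb{R}$ is
\begin{equation}
h_x=y_x-\Delta\,y_x^2=\tfrac12\big(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}
+\Delta(\sigma^3_x\sigma^3_{x+1}-1)\big)\,, \nonumber
\end{equation}
and $\tau_t$ is generated by the derivation $\delta_0=i\sum_x[h_x,\cdot\,]$. Let
$H_\Lambda$ be the sum of the $h_x$ supported in $\Lambda$. For
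$\beta,\mu\in\mathbb{R}$ we put
\begin{equation}
K_\Lambda=\beta H_\Lambda-\mu\sum_{x\in\Lambda}\sigma^3_x\,,\qquad
\rho_\Lambda=\frac{e^{-K_\Lambda}}{{\rm tr}\,e^{-K_\Lambda}}\,,\qquad
\omega(A)=\lim_{\Lambda\uparrow\mathbb{Z}}{\rm tr}(\rho_\Lambda A)\,. \label{eq:gibbs}
\end{equation}
Since $\beta$ and $t$ take both signs, both signs of the exchange coupling are covered.

Three standard results will be used.

\medskip\noindent
{\bf (A) Locality} \cite{LR,BR,NSY}. If $q$ is local and self-adjoint, the closure of
$\delta=i\sum_x[\vartheta^x(q),\cdot\,]$ generates a group of automorphisms $\alpha_t$.
For local $B$ the function $\alpha_t(B)$ is real analytic, with Taylor series
$e^{t\delta}B$, and there are constants $C,w$ such that
\begin{equation}
\|\alpha_t(B)-\Pi_N\alpha_t(B)\|\le C\,e^{w|t|-N}\,. \label{eq:LR1}
\end{equation}
Moreover, let $\mathcal{U}$ be the propagator, over a time $t$, of a time-dependent
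nearest-neighbour Hamiltonian on a finite interval whose terms have norm at most $J$.
If $X$ acts on a single site at distance at least $m$ from the support of $Z$, then
\begin{equation}
\|[\,\mathcal{U}Z\,\mathcal{U}^*,X]\|\le C_0\,\|Z\|\,\|X\|\,e^{w_0J|t|-m}\,, \label{eq:LR2}
\end{equation}
with absolute constants $C_0,w_0$.

\medskip\noindent
{\bf (B) Gibbs states in one dimension} \cite{Ar,BR}. The limit (\ref{eq:gibbs}) exists
and is a shift invariant KMS state for the flow generated by the $K_\Lambda$. It is
clustering, i.e.\ $\omega(A\,\vartheta^k(B))\to\omega(A)\omega(B)$ as $|k|\to\infty$.
For local $A$,
\begin{equation}
\sup_\Lambda\|\rho_\Lambda^{-1/2}A\,\rho_\Lambda^{1/2}\|<\infty\,. \label{eq:araki}
\end{equation}

\medskip\noindent
{\bf (C) Bogoliubov's inequality} \cite{MW}. In a finite-dimensional state
$\langle\cdot\rangle$ with density matrix proportional to $e^{-K}$, and for
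self-adjoint $Q$,
\begin{equation}
|\langle[Q,X]\rangle|^2\le\tfrac12\,\langle X^*X+XX^*\rangle\,\langle[Q,[K,Q]]\rangle\,.
\label{eq:bog}
\end{equation}

\medskip
We let $\A$ act in the GNS space $\Hh$ of $\omega$, with cyclic vector $\Omega$, and
denote its weak closure by $\M$. As for every KMS state, $\Omega$ is separating for
$\M$ \cite{BR}. The state is invariant under $\tau_t$, $\vartheta$ and $G$, which
therefore act on $\Hh$ by commuting unitaries. We write
\begin{equation}
U_tA\Omega=\tau_t(A)\Omega\,,\qquad VA\Omega=\vartheta(A)\Omega\,. \nonumber
\end{equation}
The self-adjoint generator of $U_t$ is the \emph{Liouvillean}. Clustering means that
$V^k$ tends weakly to the projection onto $\mathbb{C}\Omega$. Constants $C$ below may
depend on the model and on fixed local observables.

\section{Braid relation and transfer maps on the invariants}
\label{sec3}

Let $f$ be the solution of $f''=(1-\Delta^2)f$ with $f(0)=0$, $f'(0)=1$. Consider the
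following function of the edge invariant,
\begin{equation}
R_x(s)=1-y_x^2+\frac{y_x^2+i f(s)\,y_x}{f'(s)+i\Delta f(s)}\,. \label{eq:R}
\end{equation}
Since $f'^2+\Delta^2f^2=1+f^2$, it is unitary for real $s$. Both $R_x$ and $R_x^{-1}$
are holomorphic near the real axis, and $R_x(0)=1$, $R_x'(0)=ih_x$. For
$\Delta=\cos\gamma$, $0<\gamma<\pi$, the entries of $R_x$ are proportional to the
six-vertex weights $\sinh(s\sin\gamma-i\gamma)$, $\sinh(s\sin\gamma)$ and
$\sinh(-i\gamma)$. Hence \cite{Bax}
\begin{equation}
R_x(s)\,R_{x+1}(s+r)\,R_x(r)=R_{x+1}(r)\,R_x(s+r)\,R_{x+1}(s)\,, \label{eq:braid}
\end{equation}
and this extends to all real $\Delta$ by analytic continuation. Conjugation by $R_x$ is
the operator form of the elementary flip of \cite{PT}, with $s$ the difference of the two
exchanged parameters.

Carrying one parameter through an interval by successive flips gives the product
\begin{equation}
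W_{a,b}(s)=R_a(s)\,R_{a+1}(s)\cdots R_b(s)\,. \nonumber
\end{equation}
The derivative of (\ref{eq:braid}) at $r=0$ is Sutherland's identity \cite{Sut}
\begin{equation}
R_xR'_{x+1}-R'_xR_{x+1}=i\,(h_{x+1}R_xR_{x+1}-R_xR_{x+1}h_x)\,. \nonumber
\end{equation}
Now $h_{x+1}$ commutes with the factors of $W=W_{a,b}$ to the left of $R_x$, and $h_x$
with those to the right of $R_{x+1}$. If $\partial_x$ differentiates only the factor
$R_x$, we obtain
\begin{equation}
(\partial_{x+1}-\partial_x)W=i\,(h_{x+1}W-Wh_x)\,,\qquad a\le x<b\,. \label{eq:S}
\end{equation}
We also put $\kappa_x(s)=-iR_x'R_x^{-1}$, which is self-adjoint for real $s$.

For $A\in\A_{[l,r]}$ the operator $W_{a,b}AW_{a,b}^{-1}$ does not depend on $b\ge r$.
The \emph{transfer map} is
\begin{equation}
\Gamma_s(A)=\lim_{a\to-\infty}W_{a,r}(s)\,A\,W_{a,r}(s)^{-1}\,. \label{eq:Gamma}
\end{equation}
We need this limit, and its analyticity, for all real $s$ and not only for small $s$.

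\subsection{Existence and analyticity}

Let $W_n=W_{-n,-1}$ and $Y^a_n=W_n\,\sigma^a_0\,W_n^{-1}\in\A_{[-n,0]}$. For real $s$
the dependence of $Y_n^a$ on its leftmost site is measured by
\begin{equation}
d_n(s)=\max_a\ {\rm dist}\big(Y^a_n(s),\,\A_{[-n+1,0]}\big)\,,\qquad n\ge1\,. \nonumber
\end{equation}
We claim that $d_n(s)\to0$ as $n\to\infty$. Summation by parts gives
\begin{equation}
W_n'=\sum_{x=-n}^{-1}\partial_xW_n
=n\,\partial_{-n}W_n+\sum_{x=-n}^{-2}|x+1|\,(\partial_{x+1}-\partial_x)W_n\,. \nonumber
\end{equation}
We insert (\ref{eq:S}). The terms $h_x$ standing to the right of $W_n$ have $x\le-2$,
so they commute with $\sigma^a_0$. Therefore
\begin{equation}
\frac{d}{ds}Y^a_n=i\,[E_n(s),Y^a_n]\,,\qquad
E_n(s)=n\,\kappa_{-n}(s)+\sum_{x=-n+1}^{-1}|x|\,h_x\,. \label{eq:Yflow}
\end{equation}
This is a nearest-neighbour evolution in the variable $s$. On a fixed interval
$|s|\le S$ its terms have norm at most $nJ$, with $J$ independent of $n$.

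Choose $Z\in\A_{[-m+1,0]}$ with $\|Y^a_m(s)-Z\|\le d_m(s)$, so that $\|Z\|\le2$. The
factors $R_x$ with $x<-m$ commute with $Z$, whence $\|Y^a_n(s)-Z\|\le d_m(s)$ for all
$n\ge m$. In particular $d_n(s)$ is non-increasing in $n$. Take $n=2m$ and evolve both
$Y^a_{2m}(s)$ and $Z$ by (\ref{eq:Yflow}) from $s$ to $s'$, where $s,s'\in[-S,S]$ and
$|s'-s|\le1/(4w_0J)$. By (\ref{eq:LR2}), the evolved $Z$ commutes with every unitary at
the site $-2m$ up to an error $2C_0e^{-m/2}$. Averaging over these unitaries, we get
\begin{equation}
d_{2m}(s')\le d_m(s)+2C_0\,e^{-m/2}\,. \nonumber
\end{equation}
Since $d_m(0)=0$, finitely many such steps prove the claim on $[-S,S]$, and $S$ is
arbitrary.

The decay is now improved by submultiplicativity, as for the forgetful channels of
\cite{KW}. For complex $s$ near the real axis write
\begin{equation}
Y^a_n=Z^a_n+\sum_{b=1}^3\sigma^b_{-n}\,\Theta^{ba}_n\,,\qquad
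Z^a_n,\ \Theta^{ba}_n\in\A_{[-n+1,0]}\,. \nonumber
\end{equation}
Further factors $R_x$ act only on $\sigma^b_{-n}$. Thus the $3\times3$ matrices
$\Theta_n$ satisfy
\begin{equation}
\Theta_{n+m}=\vartheta^{-n}(\Theta_m)\,\Theta_n\,,\qquad
Y^a_{n+1}-Y^a_n=\sum_b\vartheta^{-n}(Y^b_1-\sigma^b_0)\,\Theta^{ba}_n\,. \label{eq:Theta}
\end{equation}
At a real point $s_0$ we have $\|\Theta^{ba}_n(s_0)\|\le d_n(s_0)$. Hence, for some $m$,
the bound $\|\Theta_m(s)\|\le\frac12$ holds on a complex disc around $s_0$. By
(\ref{eq:Theta}), $\Theta_n$ decays exponentially and $Y^a_n$ converges uniformly on that
disc. Also $\Theta_1(0)=0$, so $\Theta_n=O(s^n)$. Each Taylor coefficient of $Y_n^a$ at
$s=0$ is therefore independent of $n$ for large $n$.

Finally, for $A\in\A_{[l,r]}$ expand
$W_{l,r}AW_{l,r}^{-1}=A_0(s)+\sum_a\sigma^a_lA_a(s)$ with coefficients in
$\A_{[l+1,r+1]}$. The next $n$ factors replace $\sigma^a_l$ by $\vartheta^l(Y^a_n)$. So
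the convergence statements carry over to (\ref{eq:Gamma}).

\subsection{Restriction to the invariants}

Let $\Delta=\cos\gamma$ with $0\le\gamma\le\pi$. As $s\to+\infty$ we have $f\to\infty$
and $f'/f\to\sin\gamma$, so that
\begin{equation}
R_x(s)\ \longrightarrow\ 1-y_x^2+e^{i\gamma}y_x=P_x\,e^{i\gamma y_x^2}\,, \nonumber
\end{equation}
where $P_x$ exchanges the sites $x$ and $x+1$. Moving the permutations to the left, we
find that $W_{l,r}(s)$ tends, up to a phase, to
\begin{equation}
P_lP_{l+1}\cdots P_r\ \exp\Big(-\frac{i\gamma}{2}\,\sigma^3_{r+1}\sum_{x=l}^r\sigma^3_x\Big)\,.
\nonumber
\end{equation}
On each eigenspace of $\sigma^3_{r+1}$ the exponential acts on $\A_{[l,r]}$ as an
element of $G$. It thus commutes with an invariant $A\in\A_{[l,r]}$, and
$W_{l,r}AW_{l,r}^{-1}\to\vartheta(A)$. The remaining unitaries $R_x$, $x<l$, commute with
$\vartheta(A)$ and do not change the distance from it. We have proved:

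\begin{prop}\label{prop:transfer}
For local $A$ and every real $\Delta$, the limit (\ref{eq:Gamma}) exists in norm and is
real analytic in $s\in\mathbb{R}$. Its Taylor coefficients at $s=0$ are local, and
$\Gamma_0(A)=A$. If $|\Delta|\le1$ and $A$ is an invariant, then
$\|\Gamma_s(A)-\vartheta(A)\|\to0$ as $s\to+\infty$.
\end{prop}

\section{Commuting flows and the boost}
\label{sec4}

The algebraic relations of this section are those of \cite{Tet,SW}. We derive them in the
form that we need. Regard $\Gamma=\sum_ks^k\,\Gamma^{(k)}$ as a formal series of linear
maps of $\Aloc$. We have
$-i(\partial_xW_{a,b})W_{a,b}^{-1}=W_{a,x-1}\,\kappa_x\,W_{a,x-1}^{-1}$. As in section
\ref{sec3}, the Taylor series of this operator stabilizes for $a\to-\infty$ to a series
\begin{equation}
q_x(s)=\sum_{n\ge0}s^n\,\vartheta^x(q^{(n)})\,,\qquad q^{(0)}=h_0\,, \nonumber
\end{equation}
whose coefficients are local self-adjoint invariants. Define the derivations
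\begin{equation}
\delta_n=i\sum_x[\vartheta^x(q^{(n)}),\cdot\,]\,,\qquad
\delta(s)=\sum_{n\ge0}s^n\delta_n\,,\qquad
\D=i\sum_xx\,[h_x,\cdot\,]\,. \nonumber
\end{equation}
The last one is the \emph{boost}. Differentiating (\ref{eq:Gamma}) gives
$\Gamma'=\delta(s)\Gamma$, while (\ref{eq:S}) gives
$\Gamma(h_x)=h_{x+1}+q_x-q_{x+1}$. We sum the identity
$\Gamma([h_x,A])=[\Gamma(h_x),\Gamma(A)]$ over $x$, first with weight $1$ and then with
weight $x$. At each order in $s$ the sums are finite, and the results are
\begin{equation}
[\Gamma,\delta_0]=0\,,\qquad
[\Gamma,\D]=\big(\delta(s)-\delta_0\big)\Gamma=\Gamma'-\delta_0\Gamma\,. \label{eq:GD}
\end{equation}

Let $\mathcal{Z}$ be the algebra of linear maps commuting with all $\Gamma^{(k)}$. It
contains $\delta_0=\Gamma^{(1)}$. If $F\in\mathcal{Z}$, then $F$ commutes with
$[\Gamma,\D]$ by (\ref{eq:GD}), so $[F,\D]\in\mathcal{Z}$ by the Jacobi identity. The
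recursion $(k+1)\Gamma^{(k+1)}=[\Gamma^{(k)},\D]+\delta_0\Gamma^{(k)}$ now shows that
every $\Gamma^{(k)}$ lies in $\mathcal{Z}$. So the $\Gamma^{(k)}$ generate a commutative
algebra. This algebra contains the coefficients of $\delta(s)=\Gamma'\Gamma^{-1}$, and
$[\,\cdot\,,\D]$ is a derivation of it. From (\ref{eq:GD}) we get
$[\log\Gamma,\D]=\delta(s)-\delta_0$, and consequently
\begin{equation}
[\delta_m,\delta_n]=0\,,\qquad [\delta_n,\D]=(n+1)\,\delta_{n+1}\,,\qquad
\Gamma=\exp\sum_{n\ge0}\frac{s^{n+1}}{n+1}\,\delta_n\,. \label{eq:ladder}
\end{equation}

Let $\tau^{(n)}_t$ be the flow generated by $\delta_n$, so that $\tau^{(0)}=\tau$. To
integrate (\ref{eq:ladder}) we use the Fr\'echet space $\A_\infty$ of observables for
which all the seminorms $\|X\|+\sup_NN^k\|X-\Pi_NX\|$ are finite. Each of $\delta_m$,
$\D$ has norm $O(N^2)$ on $\A_{[-N,N]}$ and enlarges supports by a bounded amount. These
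maps therefore extend continuously from the dense subspace $\Aloc$ to $\A_\infty$, with
the same commutation relations. Let $B$ be local. By (\ref{eq:LR1}), applied to $B$,
$\delta_nB$ and $\delta_n^2B$, the curve $\tau^{(n)}_tB$ is differentiable in
$\A_\infty$. For $F=\delta_m$ or $F=\D$ it follows that
\begin{equation}
\frac{d}{dt}\,\tau^{(n)}_{-t}F\,\tau^{(n)}_tB=\tau^{(n)}_{-t}\,[F,\delta_n]\,\tau^{(n)}_tB\,.
\nonumber
\end{equation}
The right-hand side vanishes for $F=\delta_m$. Hence for $F=\D$ it equals the constant
$-(n+1)\delta_{n+1}B$. This yields:

\begin{prop}\label{prop:boost}
For local $B$ we have $\delta_m\tau^{(n)}_tB=\tau^{(n)}_t\delta_mB$ and
\begin{equation}
(n+1)\,t\ \tau^{(n)}_t(\delta_{n+1}B)=\tau^{(n)}_t(\D B)-\D\,\tau^{(n)}_t(B)\,. \label{eq:boost}
\end{equation}
\end{prop}

\section{Decay of correlations in the Gibbs state}
\label{sec5}

\subsection{The boost as an approximate symmetry}

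Put $\|X\|_\omega^2=\omega(X^*X+XX^*)$, and let $X\in\A_{[-N,N]}$, $N\ge1$. Choose a real
function $\phi$ with $\phi(x)=x$ for $|x|\le N+1$, $\phi(x)=0$ for $|x|\ge2N+2$, and
$|\phi(x+1)-\phi(x)|\le1$. Then $\D X=i[Q,X]$, where $Q=\sum_x\phi(x)h_x$. Since $Q$ is
an invariant, for large $\Lambda$ we have
\begin{equation}
[K_\Lambda,Q]=\beta\sum_x\big(\phi(x+1)-\phi(x)\big)\,j_x\,,\qquad j_x=[h_x,h_{x+1}]\,,
\nonumber
\end{equation}
a sum of $O(N)$ terms. As $\rho_\Lambda$ commutes with $H_\Lambda$, the expectation of
$[Q,j_x]$ equals that of $[Q-\phi(x)H_\Lambda,j_x]$. In the latter commutator only the
$h_z$ with $|z-x|\le2$ contribute, and their coefficients are at most $2$ in modulus.
So the expectation of $[Q,[K_\Lambda,Q]]$ is $O(N)$. Letting $\Lambda\uparrow\mathbb{Z}$
in (\ref{eq:bog}) gives
\begin{equation}
|\omega(\D X)|\le C\sqrt{N}\,\|X\|_\omega\,. \label{eq:MW}
\end{equation}

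More generally, suppose that $T\ge1$ and $\|X-\Pi_NX\|\le Me^{wT-N}$ for all $N$. Take
$N_0=\lceil(w+1)T\rceil$ and apply (\ref{eq:MW}) to each term of
$X=\Pi_{N_0}X+\sum_{N\ge N_0}(\Pi_{N+1}-\Pi_N)X$. With $C$ depending on $w$, we find
\begin{equation}
|\omega(\D X)|\le C\sqrt{T}\,\big(\|X\|_\omega+Me^{-T}\big)\,. \label{eq:MW2}
\end{equation}
By (\ref{eq:LR1}), this shows that $\omega(\D(A\,\tau^{(n)}_tB))=O(|t|^{1/2})$ as
$|t|\to\infty$, for local $A,B$.

Suppose that $\omega$ is invariant under $\tau^{(n)}$, as it is for $n=0$. Applying
$\omega$ to (\ref{eq:boost}) gives $t\,\omega(\delta_{n+1}B)=O(|t|^{1/2})$. So
$\omega\circ\delta_{n+1}$ vanishes on $\Aloc$, hence on $\A_\infty$, and $\omega$ is
invariant under $\tau^{(n+1)}$. Thus all the flows are implemented by unitary groups
$U^{(n)}_t$ fixing $\Omega$. They commute with $V$ and with the action of $G$.

Next we multiply (\ref{eq:boost}) on the left by $A$ and apply $\omega$. The Leibniz rule
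and $\omega\circ\delta_{n+1}=0$ lead to
\begin{align}
(n+1)\,t\ \omega\big(\delta_{n+1}(A)\,\tau^{(n)}_tB\big)
={}&\omega\big(\D(A\,\tau^{(n)}_tB)\big) \nonumber\\
&-\omega\big(\D(A)\,\tau^{(n)}_tB\big)-\omega\big(A\,\tau^{(n)}_t\D B\big)\,. \label{eq:virial}
\end{align}
The last two terms are bounded in $t$, so
\begin{equation}
\big|\omega\big(\delta_{n+1}(A)\,\tau^{(n)}_tB\big)\big|\le C\,(1+|t|)^{-1/2}\,. \label{eq:decay}
\end{equation}

Let $\K_n\subset\Hh$ be the space of vectors fixed by $U^{(n)}_t$ for all $t$.
Differentiating $\langle\chi,\tau^{(n)}_t(B)\Omega\rangle$ shows that
\begin{equation}
\K_n=\big(\delta_n(\Aloc)\Omega\big)^\perp=\big(\delta_n(\A_\infty)\Omega\big)^\perp\,.
\label{eq:Kn}
\end{equation}
By (\ref{eq:decay}) and density,
$\langle\delta_{n+1}(A)\Omega,U^{(n)}_t\psi\rangle\to0$ for every $\psi\in\Hh$. Taking
$\psi\in\K_n$ we conclude that $\K_n\subset\K_{n+1}$. Moreover, $\K_1^\perp$ and $\K_1$
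are invariant under $U_t$, by (\ref{eq:Kn}) and proposition \ref{prop:boost}.

\subsection{Absolute continuity}

Let $A$ be local and self-adjoint, $B=\delta_1A$, and
$c(t)=\langle B\Omega,U_tB\Omega\rangle$. The bound $|c(t)|\le C(1+|t|)^{-1/2}$ of
(\ref{eq:decay}) just fails to be square integrable. We improve it by using
(\ref{eq:virial}) a second time. For $T\ge1$ put
\begin{equation}
I_T=\int_T^{2T}|c(t)|^2dt\,,\qquad g(t)=\frac{\overline{c(t)}}{t}\,,\qquad
B_g=\int_T^{2T}g(t)\,\tau_t(B)\,dt\,. \nonumber
\end{equation}
Norms of $g$ are taken over $[T,2T]$, so that $\|g\|_1\le T^{1/2}\|g\|_2$ and
$\|g\|_2\le T^{-1}I_T^{1/2}$. Integrating (\ref{eq:virial}) with $n=0$ against $g$ gives
\begin{equation}
I_T\le|\omega(\D(AB_g))|+C\|g\|_1\,. \label{eq:IT}
\end{equation}
Each of $\omega(B_g^*B_g)$ and $\omega(B_gB_g^*)$ is at most
\begin{equation}
\int_T^{2T}\!\!\int_T^{2T}|g(t)|\,|g(t')|\,|c(t-t')|\,dt\,dt'\le C\,T^{1/2}\|g\|_2^2\,.
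\nonumber
\end{equation}
By (\ref{eq:araki}) we have $A\rho_\Lambda A\le C\rho_\Lambda$, and hence
$\omega(AYA)\le C\omega(Y)$ for all $Y\ge0$. Together with
$B_g^*A^2B_g\le\|A\|^2B_g^*B_g$, this gives $\|AB_g\|_\omega\le CT^{1/4}\|g\|_2$. By
(\ref{eq:LR1}), the estimate (\ref{eq:MW2}) applies to $X=AB_g$ with $M=C\|g\|_1$. So
(\ref{eq:IT}) becomes
\begin{equation}
I_T\le C\,T^{3/4}\|g\|_2\le C\,T^{-1/4}I_T^{1/2}\,,\qquad\mbox{i.e.}\qquad
I_T\le C\,T^{-1/2}\,. \nonumber
\end{equation}
Summing over $T=1,2,4,\ldots$ and using $c(-t)=\overline{c(t)}$, we get
$c\in L^2(\mathbb{R})$. By Plancherel's theorem the spectral measure of $B\Omega$ has a
density. These vectors span a dense subspace of $\K_1^\perp$. The results of this section
are summarized as follows.

\begin{prop}\label{prop:ac}
For all real $\Delta,\beta,\mu$ we have $\K_1\subset\K_n$ for every $n\ge1$, and the
Liouvillean has purely absolutely continuous spectrum on $\K_1^\perp$.
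\end{prop}

\section{Return to equilibrium}
\label{sec6}

It remains to determine $\K_1$. Let $\chi\in\K_1$ and let $A$ be local. By
(\ref{eq:ladder}), every Taylor coefficient of $\Gamma_s(A)-\tau_s(A)$ at $s=0$ is a
finite sum of terms $\delta_n(A')$, with $n\ge1$ and $A'$ local. By proposition
\ref{prop:ac} and (\ref{eq:Kn}), $\chi$ is orthogonal to all the vectors
$\delta_n(A')\Omega$. Both $\Gamma_s(A)$ and $\tau_s(A)$ are analytic on the whole real
line, so
\begin{equation}
\langle\chi,U_sA\Omega\rangle=\langle\chi,\Gamma_s(A)\Omega\rangle\qquad
\mbox{for all } s\in\mathbb{R}\,. \label{eq:key}
\end{equation}

\subsection{The case $|\Delta|\le1$: invariants}

Let $\Hh^G$ be the subspace fixed by $G$. The vectors $A\Omega$, with $A$ a local
invariant, are dense in it. Proposition \ref{prop:transfer} and (\ref{eq:key}) give
\begin{equation}
\lim_{s\to+\infty}\langle\chi,U_s\psi\rangle=\langle\chi,V\psi\rangle\,,\qquad
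\psi\in\Hh^G\,. \label{eq:limit}
\end{equation}
The left-hand side takes the same value on $V^{-1}U_t\psi$ as on $V^{-1}\psi$. Hence
$\langle\chi,U_t\psi\rangle=\langle\chi,\psi\rangle$ for all $t$, and (\ref{eq:limit})
becomes $\langle\chi,\psi\rangle=\langle\chi,V\psi\rangle$. Iterating and using
clustering, we obtain
$\langle\chi,\psi\rangle=\langle\chi,\Omega\rangle\langle\Omega,\psi\rangle$. Therefore
\begin{equation}
\K_1\cap\Hh^G=\mathbb{C}\,\Omega\,. \label{eq:neutral}
\end{equation}
Since $\Omega$ is separating, it follows that every invariant element of $\M$ which
commutes with the group $U^{(1)}_t$ is a scalar.

\subsection{The case $|\Delta|\le1$: charged observables}

Let $B$ be local of charge $m$, and let $X\in\M$ be a weak cluster point of the averages
$T^{-1}\int_0^T\tau^{(1)}_t(B)\,dt$ as $T\to\infty$. Then $X$ has charge $m$. By the mean
ergodic theorem, $X\Omega$ is the projection of $B\Omega$ onto $\K_1$. As $\Omega$ is
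separating, $X$ commutes with $U^{(1)}_t$. For $m=0$ we already know that $X$ is a scalar.

For $m\ne0$ we regard $X_k=V^kXV^{-k}$ and $X_k^*$ as a new pair of fields on the chain,
and pass again to their invariants
\begin{equation}
XX^*\,,\qquad X^*X_k\quad(k\in\mathbb{Z})\,. \nonumber
\end{equation}
These commute with $U^{(1)}_t$, so they are scalars. In particular $X$ is $\|X\|$ times a
unitary, and
\begin{equation}
\|X\|^2=\|X^*X_k\|=|\langle X\Omega,V^kX\Omega\rangle|\,. \nonumber
\end{equation}
The right-hand side tends to $|\langle\Omega,X\Omega\rangle|^2$, which is zero because
$m\ne0$. Thus $X=0$. The projection onto $\K_1$ therefore maps $\Aloc\Omega$ into
$\mathbb{C}\Omega$, and $\K_1=\mathbb{C}\Omega$.

By proposition \ref{prop:ac} and the Riemann--Lebesgue lemma, $U_t$ now tends weakly to
the projection onto $\mathbb{C}\Omega$. For $B\in\A$ and $Z_1,Z_2$ in the commutant of
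$\M$ this gives
\begin{equation}
\langle Z_1\Omega,\tau_t(B)Z_2\Omega\rangle=\langle Z_2^*Z_1\Omega,U_tB\Omega\rangle\
\longrightarrow\ \omega(B)\,\langle Z_1\Omega,Z_2\Omega\rangle\,. \nonumber
\end{equation}
The vectors $Z_i\Omega$ are dense, because $\Omega$ is separating for $\M$. So the bounded
family $\tau_t(B)$ converges weakly to $\omega(B)1$, which implies both (\ref{eq:RtE})
and (\ref{eq:mix}).

\subsection{The case $|\Delta|>1$}

Here $f(s)=\nu^{-1}\sin\nu s$, with $\nu=\sqrt{\Delta^2-1}$. At $s=\pi/\nu$ formula
(\ref{eq:R}) gives $R_x=\sigma^3_x\sigma^3_{x+1}$. Hence
$W_{a,b}=\sigma^3_a\sigma^3_{b+1}$ and $\Gamma_{\pi/\nu}(A)=A$. By (\ref{eq:key}),
$U_{\pi/\nu}$ is the identity on $\K_1$, so the spectrum on $\K_1$ is contained in
$2\nu\mathbb{Z}$.

\medskip
Combining the three cases with proposition \ref{prop:ac}, we arrive at the main result.

\begin{thm}\label{thm:main}
Let $\beta,\mu\in\mathbb{R}$, and let $\omega$ be the Gibbs state (\ref{eq:gibbs}) of the
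infinite XXZ chain.
\begin{enumerate}
\item[\rm(i)] If $|\Delta|\le1$, the Liouvillean has purely absolutely continuous spectrum
on $\Omega^\perp$. For every $B\in\A$ we have $\tau_t(B)\to\omega(B)1$ in the weak
operator topology as $t\to\pm\infty$. In particular, the chain is mixing and returns to
equilibrium.
\item[\rm(ii)] If $|\Delta|>1$, the Liouvillean has no singular continuous spectrum, and
its eigenvalues lie in $2\sqrt{\Delta^2-1}\;\mathbb{Z}$.
\end{enumerate}
\end{thm}

\begin{rem}
Adding a field term $\lambda\sum_x\sigma^3_x$ to the Hamiltonian shifts the Liouvillean
by the constant $2\lambda m$ on the subspace of charge $m$. Part (i) therefore holds for
the dynamics in any longitudinal field. It also shows that the dynamics is weakly
asymptotically abelian, and that $\M$ contains no integrals of motion other than the
scalars.
\end{rem}

\section{Chains with more components}
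\label{sec7}

Let each site carry the space $\mathbb{C}^d$. Suppose that $R(s)$, $s\in\mathbb{R}$, is a
real analytic family of unitaries on $\mathbb{C}^d\otimes\mathbb{C}^d$ which satisfies
(\ref{eq:braid}) and
\begin{equation}
R(0)=1\,,\qquad \lim_{s\to+\infty}R(s)=\zeta P\,,\qquad |\zeta|=1\,, \label{eq:hyp}
\end{equation}
where $P$ is the permutation. Put $h=-iR'(0)$. In (\ref{eq:gibbs}) replace $\mu\sigma^3$
by a Hermitian matrix $\boldsymbol{\mu}$ such that
$\boldsymbol{\mu}\otimes1+1\otimes\boldsymbol{\mu}$ commutes with $h$.

The results (A)--(C) do not depend on $d$. In section \ref{sec3} we replace the Pauli
matrices by an orthonormal basis of traceless Hermitian matrices, which changes only
constants. The construction of $\Gamma_s$, sections \ref{sec4} and \ref{sec5}, and the
identity (\ref{eq:key}) did not otherwise use the explicit form (\ref{eq:R}). By
(\ref{eq:hyp}) we now have $\Gamma_s(A)\to\vartheta(A)$ for every local $A$. So the proof
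of (\ref{eq:neutral}) applies with trivial $G$, and gives $\K_1=\mathbb{C}\Omega$.

\begin{thm}
The conclusions of theorem \ref{thm:main}\,{\rm(i)} hold for every such chain and every
$\beta\in\mathbb{R}$.
\end{thm}

The $SU(d)$ chain $h=P-1$ corresponds to $R(s)=(1+isP)/(1+is)$. The integrable isotropic
chain of spin $S$ corresponds to the solution \cite{KRS}
\begin{equation}
R(s)=\sum_{j=0}^{2S}\ \prod_{k=1}^{j}\frac{k+is}{k-is}\ \mathcal{P}_j\,, \nonumber
\end{equation}
where $\mathcal{P}_j$ projects onto total spin $j$. Its limit is
$\sum_j(-1)^j\mathcal{P}_j=(-1)^{2S}P$.

\section{Conclusions and perspectives}
\label{sec8}

We have shown that the Heisenberg chain returns to equilibrium at every positive
temperature. The boost forces any part of an observable that does not decay to be fixed
by all the higher flows. On the invariants of the symmetry group these flows, together
with the time evolution, sum up to transfer maps which reach the shift, and spatial
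clustering then leaves only the constants. No information on Bethe eigenstates is needed.

For $|\Delta|>1$ we have not proved return to equilibrium. The transfer maps are then
periodic in $s$, and theorem \ref{thm:main}\,(ii) only reduces the question to the absence
of eigenvectors other than $\Omega$. The estimate (\ref{eq:decay}) gives a rate of decay
for a dense set of vectors in $\K_1^\perp$, but not for a prescribed observable such as
$\sigma^3_0$. Our results also do not cover ground states, asymptotic abelianness in norm,
or initial states which differ from $\omega$ globally.

\end{document}
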